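# Tensor Products and Branching of Parabolic Positive Representations of $\mathcal U_q(\mathfrak g_{\mathbb R})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be any simple Lie algebra. We show that every tensor product of parabolic positive representations of $\mathcal U_q(\mathfrak g_{\mathbb R})$, and its restriction to every standard Levi subalgebra, is a direct integral of irreducible constituents of parabolic positive representations. A single parabolic type suffices. It is given by a Demazure product, and the parameters fill an explicit affine space. The resulting class is a braided tensor category. The proof rests on a positive commutator estimate for the ribbon operator, which comes from the operator monotonicity of the phase of the quantum dilogarithm.

## 1 Introduction

### Positive representations of $\mathcal U_q(\mathfrak g_{\mathbb R})$

Ponsot and Teschner [PT] found that a family of representations of $\mathcal U_q(\mathfrak{sl}(2,\mathbb R))$ by positive self-adjoint operators is closed under tensor product. This family was extended to all types in [FI, Ip1, Ip2], and Frenkel and Ip conjectured that closure persists. Schrader and Shapiro [SS1, SS2] proved this in type $A$. They transformed the Casimirs into $q$-Toda Hamiltonians by flips of triangulations, and then diagonalized them.

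These representations quantize induction from a Borel subgroup. In [Ip4], Ip constructed *parabolic positive representations* $\mathcal P^J_\lambda$ for every set $J$ of simple roots. In Section 7 of that paper he asked how their tensor products decompose, and whether they form a continuous braided tensor category. He also pointed out that the method of flips is not available, since the quivers no longer come from triangulated surfaces.

### Main results

Let $w_J$ be the longest element of $W_J$, and put $w^J=w_0w_J$. Berenstein and Kazhdan [BK, Proposition 2.30] showed that the Demazure product $w^{J_1}*w^{J_2}$ has the form $w^{J_1\star J_2}$. The operation $\star$ was tabulated by He [He]. We prove the following (Theorem 5.1, Corollary 5.6).

**Main Theorem.** *The tensor product $\mathcal P^{J_1}_{\lambda_1}\otimes\mathcal P^{J_2}_{\lambda_2}$ is a direct integral of irreducible subrepresentations of the $\mathcal P^{J_1\star J_2}_\nu$, where $\nu$ runs over an explicit affine space. Each of these $\mathcal P^{J_1\star J_2}_\nu$ is weakly contained in the tensor product. The analogous statement holds for any number of factors and after restriction to any standard Levi subalgebra.*

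Irreducibility of $\mathcal P^J_\nu$ is stated in [Ip4]. Its strong form, triviality of the commutant, is proved in [IT] for $J=\emptyset$ in type $A$. We neither use nor prove it. Wherever it holds, the components are the $\mathcal P_\nu^{J_1\star J_2}$ themselves. We determine the support of the decomposition, but not its measure class or multiplicities.

### The half twist

We do not diagonalize any operator. Instead we factor the unitary $T$ interchanging the generators $E_i$ and $F_{i^*}$ into Gaussians and quantum dilogarithms of simple generators, all with the same sign (Theorem 4.4). We then find an observable that decreases under $T^2$ and is bounded by conserved quantities. Its increments are therefore summable. This forces the given representation to be a limit of conjugates of an explicit direct integral of parabolic positive representations.

Positive commutator arguments of this kind go back to Putnam and Kato [Kt]. The use of Dehn twists in this subject goes back to Kashaev [Ka].

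### Geometric interpretation

The tensor product quantizes functions on the positive part of a product of partial flag varieties. The limiting model corresponds to its horospherical degeneration, so the theorem is analogous to the scattering theory of spherical varieties in [SV]. In the positive setting, it says that the most degenerate model already accounts for the whole spectrum.

### Outline

Section 2 contains preliminaries. Section 3 describes $\mathcal P^J_\lambda$ in terms of words. Section 4 constructs the $\mathcal R$ operator, a normal form for tensor products, and the half twist. Section 5 proves the Main Theorem. Section 6 gives examples, and Section 7 discusses what remains open.

## 2 Preliminaries

Let $\mathfrak h$ be the real span of the simple roots $\alpha_i$, $i\in I$. Write $(\alpha_i,\alpha_i)=2d_i$, with $d_i=1$ for long roots. Put $q=e^{\pi\mathrm i b^2}$, where $0<b<1$ and $b^2\notin\mathbb Q$.

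Sums and inequalities of non-negative self-adjoint operators are meant in the form sense, and their limits in the strong resolvent sense.

### 2.1 Weyl families

For non-negative self-adjoint $X,Y$, we write $\Omega(X,Y)=c$ if
$$X^{\mathrm is}Y^{\mathrm it}=e^{\pi \mathrm i b^2stc}\,Y^{\mathrm it}X^{\mathrm is}\qquad(s,t\in\mathbb R),$$
with $0^{\mathrm is}=0$. Formally, $XY=q^{-c}YX$. A *Weyl family* is a finite family of injective operators pairwise related in this way. A *monomial* is the exponential of a real linear combination of their logarithms. We write monomials commutatively, as in $XY$ or $X/Y$.

We use two conventions throughout.

*Adjoining.* We may adjoin an operator with prescribed values of $\Omega$. To do so, pass to $\mathcal H\otimes L^2(\mathbb R)$, replace each $X$ by $X\otimes e^{c_Xu}$, and add $1\otimes e^{p}$, where $u,p$ are position and momentum. This replaces the family by a direct integral of its rescalings. All our operators depend continuously on rescalings, so identities and inequalities proved after adjoining hold for the original family.

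*Mirror images.* An antiunitary conjugation reverses the sign of $\Omega$. Every statement therefore has a mirror image.

### 2.2 Quantum dilogarithm

Put $\theta=1/(d_ib^2)$. In the integral form of [Wo], the quantum dilogarithm is $G_i=e^{-\mathrm if_i}$, where
$$f_i(X)=\frac1{2\pi}\int_0^\infty\frac{X\log(1+s^{-\theta})}{1+sX}\,ds,\qquad
\varphi_i(X):=Xf_i'(X)=\frac{\theta}{2\pi}\int_0^\infty\frac{X}{1+sX}\,\frac{ds}{1+s^\theta}.\tag{2.1}$$
It is the function $g_{b_i}^*$ of [Ip2]. We drop the index when it is clear. Both $f$ and $\varphi$ are operator monotone, and $1+f(X)$ is comparable to $1+(\log_+X)^2$.

If $\Omega(X,Y)=2d_i$, then
$$G(Y)XG(Y)^*=X+XY,\qquad G(X)^*YG(X)=XY+Y,\qquad G(X+Y)=G(X)G(Y).\tag{2.2}$$
See [Wo, BT], and [DSSV, IT] for the identification with form sums.

We also need the inequality
$$G_i(Z)^*XG_i(Z)\ge X\qquad\text{if }0\le\Omega(Z,X)\le2.\tag{2.3}$$
Indeed, $f$ preserves the upper half plane. Hence $X^{1/2}G(Z)^*X^{-1/2}=G(q^{\Omega(Z,X)/2}Z)^{-1}$ is a contraction.

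Finally, suppose $G(aX_n)\to N(a)$ strongly for all $a>0$, where $N(a)$ is unitary and tends to $1$ as $a\to0$. Then $X_n$ converges to an operator $X$, and $N(a)=G(aX)$. This holds because the functions $\int k(a)G(aX)\,da$, $k\in C_c^\infty(0,\infty)$, generate $C_0[0,\infty)$.

### 2.3 Words and Coxeter moves

A *letter of color* $i$ is a member of a Weyl family that has been assigned the weight $\alpha_i$. For operators with weights, we say that $x$ *precedes* $y$, or $y$ *follows* $x$, if $\Omega(x,y)=(\operatorname{wt}x,\operatorname{wt}y)$. A *word* is a sequence of letters, each preceding the later ones. It is *reduced* if its colors form a reduced expression.

A *system* is a family $X=(X_j)$ of non-negative operators indexed by colors. The system of a word has as $X_j$ the sum of the letters of color $j$. Systems are added color by color, and inside such sums a word stands for its system.

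An operator built from some letters has *weight zero* if it is unchanged by all rescalings $x\mapsto e^{(\beta,\operatorname{wt}x)}x$. It then commutes with any operator that precedes all of these letters or follows all of them.

If $t$ has weight $\beta$ and precedes a letter $x$ of color $j$, then $t\,x^{-\langle\beta,\alpha_j^\vee\rangle}$ has weight $s_j\beta$ and follows $x$. Iterating defines the *transport* $\mu_x(t)$ of $t$ through a word $x$.

We quote the quantum Coxeter moves in the following form.

**Theorem 2.1** ([FG1, FG2, Ip1, Ip2, Ip3]). *Suppose a Coxeter move is applied to the colors of a word $x$. There is a word $x'$ with the new colors that has the same system and the same transports. Its letters are $Um_kU^*$, where the $m_k$ are monomials of the appropriate weights, and $U$ is a product of factors $G(m)^{\pm1}$ with $m$ a weight zero monomial in the moved letters. The tropicalization of the move is Lusztig's transition map.*

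Two adjacent letters $y,x$ of the same color can also be *contracted* to $y+x=G(x/y)\,y\,G(x/y)^*$. Moves and contractions turn any word into a reduced word with the same system. We call it the *reduction*. Its Weyl group element is the Demazure product of the colors. The next lemma shows that it does not depend on the steps taken.

**Lemma 2.2** (Rigidity). *Let $x,x'$ be words with the same reduced sequence of colors. A unitary that conjugates the system of $x$ to that of $x'$ conjugates each $x_k$ to $x_k'$.*

This is an operator form of Feigin's conjecture, proved algebraically in [Be]. For related generation results in classical types see [DSSV, DJM].

*Proof.* Let $(j_1,\dots,j_n)$ be the colors and $w$ their product. By [Be, (0.7)], for every homogeneous linear form $\xi$ on $\mathcal U_q(\mathfrak n_-)$, the expression
$$\sum_a\xi\big(F_{j_1}^{[a_1]}\cdots F_{j_n}^{[a_n]}\big)\,x_1^{a_1}\cdots x_n^{a_n}$$
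is a polynomial in the system of $x$. Here brackets denote divided powers, and we use that $q$ is not a root of unity.

In the module of highest weight $\rho$, take the matrix coefficients from the highest vector to the extremal vectors of weights $w\rho$ and $s_{j_1}w\rho$. In each case exactly one term survives. We obtain nonzero multiples of $x_1^{a_1}x_2^{a_2}\cdots x_n^{a_n}$ and $x_2^{a_2}\cdots x_n^{a_n}$, with $a_1>0$.

These identities hold on the Gaussian-smeared vectors of the Weyl family, which form an invariant core for all monomials. Pairing such vectors for $x$ and $x'$ shows that the unitary intertwines both monomials. It therefore intertwines $x_1$ and $x_1'$. Remove these letters using the last identity in (2.2), and induct. ∎

## 3 Parabolic positive representations

### 3.1 Strand operators

Let $x$ be a reduced word for $w$, and let $t$ be a letter of color $i$ preceding it.

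If $s_iw<w$, we say that $x$ *absorbs* $t$. We move $x$ to begin with color $i$, and put $\mathsf e(t,x)=t/x_1$ and $M=0$. This is well defined by rigidity.

If $w^{-1}\alpha_i=\alpha_j$ is simple, we say that $t$ *passes through* $x$. Then $M=\mu_x(t)$ is a letter of color $j$. The following is an operator form of the Decomposition Lemma of [Ip4].

**Lemma 3.1.** *If $t$ passes through $x$, there is a non-negative operator $\mathsf e(t,x)$, built from $t$ and $x$, of weight zero and linear in $t$, such that*
$$\mathsf e(t,xy)=M/y+\mathsf e(t,x)\tag{3.1}$$
*for a letter $y$ of color $j$ following $t$ and $x$. In both the absorbing and the passing case,*
$$G(a\mathsf e)\,(at+x)\,G(a\mathsf e)^*=x+aM\qquad(a>0).\tag{3.2}$$

*Proof.* In the absorbing case (3.2) follows from (2.2).

In the passing case, move the reduced word $(at,x)$ to $(\tilde x,\tilde y)$, where $\tilde x$ has the colors of $x$. Let $U=G(a\,\mathsf e(t,xy))$. By the absorbing case and rigidity, $U$ conjugates $\tilde x$ to $x$ and $\tilde y+y$ to $y$. In particular $\tilde y\to0$ as $a\to 0$.

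By (2.2), $N(a)=U\,G(\tilde y/y)^*$ commutes with $y$. It has weight zero, so it is also unchanged when $y$ alone is rescaled. Hence it lies in the algebra of $t$ and $x$. Rescaling $y\to\infty$ gives $N(a)=\lim U$. By Section 2.2, $N(a)=G(a\mathsf e)$ for a non-negative operator $\mathsf e$.

Now $N(a)$ conjugates $(\tilde x,\tilde y)$ to $(x,\hat y)$ for some $\hat y$. Adjoin $\tau$ of weight $\alpha_i$ preceding everything. Its transport through $(at,x)$ is $\mu_x(\tau)(aM)^{-2}$. This operator commutes with $N(a)$, so it is also the transport through $(x,\hat y)$, namely $\mu_x(\tau)\hat y^{-2}$. Thus $\hat y=aM$. This gives (3.2), and also $U=G(aM/y)G(a\mathsf e)$, which is (3.1). ∎

It follows from (3.1) that
$$\mathsf e(t,xx')=\mathsf e(M,x')+\mathsf e(t,x)\tag{3.3}$$
whenever $xx'$ is reduced, $t$ passes through $x$, and $\mathsf e(M,x')$ is defined.

For $t$ following $x$, the mirror construction defines $\mathsf e(x,t)$. In the passing case,
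$$\mathsf e(x,M)=\mathsf e(t,x).\tag{3.4}$$
To see this, note that both sides satisfy (3.2). By rigidity, the ratio of their dilogarithms commutes with $t$. It is therefore independent of $a$, and so equals $1$.

### 3.2 The representations $\mathcal P_\lambda^J$

Put $w=w^J$. A word for $w$ absorbs or passes every color, and the outgoing colors are those in $J$.

Take a word $x^Lx^R$, where $x^L$ is reduced for $w$ and $x^R$ is reduced for $w^{-1}$. Take commuting operators $K_\beta$, with $\log K_\beta$ linear in $\beta\in\mathfrak h$, such that $K_\beta$ has weight $\beta$ and precedes all letters. Then $K_\beta^{-1}$, also given weight $\beta$, follows all letters.

Let $M^L_\gamma$ be the transport of $K_{w\gamma}$ through $x^L$. Let $M^R_\gamma$ be the backward transport of $K_{w\gamma}^{-1}$ through $x^R$. The central monomials of this Weyl family are
$$Z_\gamma=M^L_\gamma/M^R_\gamma,\qquad\gamma\in\mathfrak h.\tag{3.5}$$

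**Definition 3.2.** Let $\lambda\in\mathfrak h$ be orthogonal to $\alpha_j$ for all $j\in J$. The space of $\mathcal P^J_\lambda$ is the irreducible representation $L^2(\mathbb R^{l(w)})$ of the Weyl family in which $Z_\gamma=e^{(\lambda,\gamma)}$. The generators are $K_i=K_{\alpha_i}$ and
$$F=x^L+x^R,\qquad E_i=E_i^R+E_i^L,\qquad E_i^L=\mathsf e(K_i,x^L),\qquad E_i^R=\mathsf e(x^R,K_i^{-1}).$$

Up to a linear change of $\lambda$, this is the representation of [Ip4, Section 5]. The letters are the terms of the telescopic sums there, and $E^L,E^R$ come from the two generalized Heisenberg doubles.

For $J\subset S\subset I$, the same definition with $w=w_Sw_J$ gives a representation $\mathcal P^{J,S}_\lambda$ of the Levi subalgebra generated by all $K_\beta$ and by $E_i,F_i$ for $i\in S$.

Since $M^L_{\alpha_j}=M^R_{\alpha_j}$ for $j\in J$, (3.2) and its mirror image give
$$G(aE_i)(aK_i+F)G(aE_i)^*=F+aK_i^{-1}.\tag{3.6}$$
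Tensor products are defined by
$$\Delta E_i=1\otimes E_i+E_i\otimes K_i,\qquad\Delta F_i=F_i\otimes1+K_i^{-1}\otimes F_i,\qquad \Delta K_\beta=K_\beta\otimes K_\beta.$$
In a tensor product, $F$ is again the system of a word, and (3.6) still holds.

### 3.3 Approximation by words

The next lemma reflects the rotation symmetry of the triangle established in [GS]. We give a direct proof.

**Lemma 3.3.** *Let $x$ be a reduced word for $w_Sw_J$, preceded by letters $t_i$ of color $i$, $i\in S$. After adjoining letters following $x$, the operators $\mathsf e(t_i,x)$ are limits of finite sums $\sum_{i_r=i}C_r$. Each $C_r$ has weight zero and is linear in $t_{i_r}$, and*
$$\Omega(C_r,C_{r'})=(\alpha_{i_r},\alpha_{i_{r'}})+\Omega(t_{i_r},t_{i_{r'}})\qquad(r<r').$$

*Proof.* By (3.1), we may append a word for $w_J$ and rescale it to infinity. So assume $J=\emptyset$, and define $j^*$ by $w_S\alpha_j=-\alpha_{j^*}$.

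Append a letter $p$ of color $j$. Move $x$ to end with a letter $y$ of color $j$, and contract $y$ with $p$. If $i\ne j^*$, then $\mathsf e(t_i,x)$ does not change, because some reduced expression begins with $i$ and ends with $j$. If $i=j^*$, only the term $M/y$ of (3.1) changes. By (2.2),
$$M/y=C+M/(y+p),\qquad C=G(p/y)\,(Mp/y^2)\,G(p/y)^*.$$
The operator $C$ commutes with the new word and with all later letters.

Append in this way the letters of a reduced word $x'$ for $w_S$, each multiplied by $s>0$. We obtain
$$\mathsf e(t_i,x)=\sum_{i_r=i}C_r+\mathsf e(t_i,x''),$$
where $x''$ is the reduction of $(x,sx')$. For $r<r'$, the operator $C_r$ commutes with every ingredient of $C_{r'}$ except $t_{i_{r'}}$. This gives the stated value of $\Omega$.

Finally, $x''/s$ is the reduction of $(x/s,x')$. Contracting the letters of $x/s$ into $x'$ shows that it tends to $x'$ as $s\to\infty$. Hence $\mathsf e(t_i,x'')\to0$. ∎

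Call a system *approximable* if, up to unitary equivalence and adjoining, it is a limit of systems of words. By the lemma and its mirror image, $E$ is approximable in $\mathcal P_\lambda^J$. It is then approximable in all tensor products of these representations.

**Corollary 3.4.** *Let $k,l$ be adjacent nodes, with $s_ks_l$ of order $m_{kl}$. Let $x$ be an alternating word in $k,l$ of length $m_{kl}-1$. Suppose $t_k,t_l$ both precede $x$ or both follow it, and $\Omega(t_l,t_k)=-(\alpha_k,\alpha_l)$. Then their strand operators satisfy*
$$G_l(\mathsf e_l)^*\,\mathsf e_k\,G_l(\mathsf e_l)\ge\mathsf e_k.$$

*Proof.* It suffices to treat the approximating sums. Fix a term $C$ of color $k$. Split the sum of color $l$ as $Y'+Y''$, the terms before and after $C$. Then $Y'$ commutes with $C$, and $\Omega(Y'',C)=-2(\alpha_k,\alpha_l)\in(0,2]$. Apply (2.2) and (2.3), and sum over $C$. ∎

## 4 The $\mathcal R$ operator and the half twist

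### 4.1 Group-like elements

**Definition 4.1.** Let $X,Y$ be systems, and let $t=(t_l)$, $t'=(t_l')$ be families of letters, some possibly zero. We say that $Y$ *carries $t$ across $X$ to $t'$* if
$$G(aY_l)(at_l+X)G(aY_l)^*=X+at'_l\qquad\text{for all $l$ and all $a>0$,}$$
and the following compatibility conditions hold.

- The nonzero $t_l$ commute, and their weights have the same inner products as the $\alpha_l$.
- Each $t_l$ precedes $X$, and follows $Y$ when it is given color $l$.
- The same holds for $t'$, with "precedes" and "follows" exchanged.

By (2.2), the component of color $j$ of this relation reads
$$G(aY_l)\,G(ac\,t_l)\,G(cX_j)=G(cX_j)\,G(ac\,t_l')\,G(aY_l)\qquad(a,c>0),$$
where letters not of color $j$ are omitted. The relation is therefore symmetric: *$X$ carries $t'$ across $Y$ to $t$*, with indices and colors exchanged. For example, (3.6) says that $E$ carries $K$ across $F$ to $K^{-1}$. Hence $F$ carries $K^{-1}$ across $E$ to $K$.

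For a word $z$ with colors $j_k$, and a system $Y$ commuting with it, put
$$\Theta(z,Y)=G(z_1Y_{j_1})\cdots G(z_nY_{j_n}).$$
This is the unitary form of the group-like element of [Be].

Suppose $Y$ is the system of a word $y$. Expand $\Theta(z,Y)$ into factors $G(z_ky_r)$, over pairs of equal color. The factors $(k,r)$ and $(k',r')$ commute when $k<k'$ and $r>r'$. Reordering gives $\Theta(z,Y)=\Theta(y,Z)$, where $Z$ is the system of $z$.

Consequently, for approximable $Y$, the operator $\Theta(z,Y)$ depends only on $Z$ and $Y$, and is natural for intertwiners of either. We denote it by $\Theta(Z,Y)$ or $\Theta(Y,Z)$.

**Lemma 4.2.** *Let $Y$ carry $t$ across $X$ to $t'$, and let $Z$ commute with all of these. Suppose one of $Y,Z$ is the system of a word and the other is approximable. Then*
$$\Theta(Z,Y)\,(Zt+X)\,\Theta(Z,Y)^*=X+Zt'.$$

*Proof.* Suppose $Z$ comes from a word $z$. Then $z_kY_{j_k}$ commutes with $z_{k'}t_{j_{k'}}$ for $k'<k$, and with $z_{k'}t'_{j_{k'}}$ for $k'>k$. So the factors of $\Theta$ move the letters across $X$ one at a time, starting from the last. The other case follows by taking limits. ∎

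For two mutually commuting Cartan families $K,A$, put $\Gamma(A)=\exp\big(\mathrm i(\log K,\log A)/\pi b^2\big)$. If $Y$ commutes with $A$ and $\Omega(K_\beta,Y)=(\beta,\alpha)$, conjugation by $\Gamma(A)$ sends $Y$ to $YA_\alpha$. The same holds with $K$ and $A$ exchanged.

### 4.2 Normal form of a tensor product

On a tensor product of two factors, let $\Gamma$ be the Gaussian of the two Cartan families. It conjugates $\Delta F$ to $F\otimes K+1\otimes F$, and $\Delta E$ to $K^{-1}\otimes E+E\otimes1$. By Lemma 4.2,
$$\mathcal R=\Theta(F\otimes1,1\otimes E)\,\Gamma\tag{4.1}$$
is a unitary intertwining $\Delta$ and $\Delta^{op}$. Applying only half of $\Theta$ gives a normal form.

**Proposition 4.3.** *The product $\mathcal P^{J_1}_{\lambda_1}\otimes\cdots\otimes\mathcal P^{J_m}_{\lambda_m}$ is unitarily equivalent to the following variant of Definition 3.2.*

- *The word $x^L$ is $x^1\cdots x^m$, where the block $x^s$ is reduced for $w^{J_s}$. The word $x^R$ has the reversed colors.*
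- *$E_i^L=\sum_s\mathsf e(t_s,x^s)$, where $t_1=K_i$ and $t_{s+1}=\mu_{x^s}(t_s)$. The sum ends at the first absorbing block, if there is one. The operator $E_i^R$ is its mirror image.*
- *With $w=w^{J_1}\cdots w^{J_m}$ in (3.5), we have $Z_\gamma=e^{(\nu_0,\gamma)}$, where*
$$\nu_0=\sum_{s=1}^m\big(w^{J_{s+1}}\cdots w^{J_m}\big)^{-1}\lambda_s.\tag{4.2}$$

*Proof.* By induction, put the last $m-1$ factors in normal form. Conjugate by $\Theta(x^R\otimes1,1\otimes E)\Gamma$, where $x^R$ belongs to the first factor. This $\Theta$ commutes with $x^L\otimes K$ and $E^L\otimes1$.

In the first factor, $E^R$ carries the letters $M_{\alpha_j}$, $j\in J_1$, across $x^R$ to $K^{-1}$. Use the symmetric form of this relation, together with (3.6) in the second factor. Lemma 4.2 then gives the new generators
$$x^L\otimes K+1\otimes F+x^R\otimes K^{-1},\qquad E_i^R\otimes1+M_{\alpha_j}\otimes E_j+E_i^L\otimes1.$$
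The middle term of the second expression is present exactly when $w^{J_1}\alpha_j=\alpha_i$ for some $j$. This is the asserted form.

The transport of $K\otimes K$ through $x^L\otimes K$ is $M^L_\gamma\otimes K_\gamma$, and similarly on the right. This gives (4.2). ∎

### 4.3 The half twist

Let $\pi$ be as in Proposition 4.3, and fix $S\subset I$. In this subsection all indices lie in $S$, and all Gaussians are taken over the span of its roots.

Take an auxiliary irreducible Weyl family consisting of a reduced word $z$ for $w_S$, with system $X$, and two Cartan families $A,B$. We require that $A$ precede $z$ and $B$, and that $z$ precede $B$. Put
$$e_j=\mathsf e(A_j,z),\qquad e_j'=\mathsf e(z,B_j),\qquad N_j=B_{j^*}\,\mu_z(A_j).$$
The $N_j$ commute with each other and with $z$. Also $A$ commutes with $e'$, and $B$ commutes with $e$. Counting weights gives
$$\Omega(N_j,A_l)=\Omega(N_j,e_l)=(\alpha_j,\alpha_l),\qquad\Omega(N_j,B_l)=\Omega(N_j,e'_l)=-(\alpha_{j^*},\alpha_l).$$

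There are three carrying relations:

1. $e$ carries $A$ across $X$ to $0$.
2. $e'$ carries $0$ across $X$ to $B$.
3. $e'$ carries $(N_{l^*})_l$ across $e$ to $0$, where $N_j$ has color $j$.

The first two are (3.2). For the third, $e_l'$ commutes with $e_j$ when $j\ne l^*$, as one sees in a word beginning with $j$ and ending with $l$. When $j=l^*$, decompose $e_j$ by (3.1). Then $e_l'=B_l/y$ commutes with the second term, and $\Omega(e_l',M/y)=2d_l$. Since $e_l'M/y=N_j$, (2.2) applies.

**Theorem 4.4.** *The unitary*
$$T=\Gamma(N)^{-1}\,\Theta(F,e)\,\Gamma(A)\,\Theta(X,E)\,\Gamma(B)^{-1}\,\Theta(F,e')\tag{4.3}$$
*acts trivially on the auxiliary space. Conjugation by $T$ sends $E_j\mapsto F_{j^*}$, $F_j\mapsto E_{j^*}$ and $K_\beta\mapsto K_{w_S\beta}$. In particular $T^2$ commutes with the Levi subalgebra.*

In rank one, (4.3) is a unitary analogue of Saito's formula [Sa] for Lusztig's braid operator.

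*Proof.* Conjugate by the six factors in turn. Lemma 4.2 and the symmetric forms of the carrying relations give the first three rows of the table. The last three rows follow from weights.

| start | $\Theta(F,e')$ | $\Gamma(B)^{-1}$ | $\Theta(X,E)$ | $\Gamma(A)$ | $\Theta(F,e)$ | $\Gamma(N)^{-1}$ |
|---|---|---|---|---|---|---|
| $X_j$ | $X_j+F_jB_j$ | $X_jK_j+F_j$ | $F_j+X_j/K_j$ | $F_jA_j+X_j$ | $X_j$ | $X_j$ |
| $e_j'/K_j+E_j$ | $E_j+e_j'K_j$ | $E_jB_j+e_j'$ | $e_j'$ | $e_j'$ | $e_j'+F_{j^*}N_{j^*}$ | $e_j'K_{j^*}+F_{j^*}$ |
| $F_{j^*}N_j+e_j$ | $e_j$ | $e_j$ | $e_j+E_jA_j$ | $e_j/K_j+E_j$ | $E_j+e_jK_j$ | $E_jN_j+e_j$ |
| $B_j/K_j$ | $B_j/K_j$ | $B_j/K_j$ | $B_j/K_j$ | $B_j$ | $B_j$ | $B_jK_{j^*}$ |
| $A_j$ | $A_j$ | $A_jK_j$ | $A_jK_j$ | $A_jK_j$ | $A_jK_j$ | $A_j$ |
| $N_jK_{j^*}$ | $N_jK_{j^*}$ | $N_j$ | $N_j$ | $N_j/K_j$ | $N_j/K_j$ | $N_j/K_j$ |

By rows 1 and 5 and rigidity, $T$ fixes $z$ and $A$. Row 6 then gives $B_jK_j\mapsto B_j/K_{j^*}$. Together with row 4, this shows that $B$ is fixed and $K_j\mapsto K_{j^*}^{-1}$. So $T$ commutes with the whole auxiliary family.

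Cancelling the known terms in rows 2 and 3 gives the images of $E$ and $F$. Finally, every factor commutes with $K_\beta$ when $\beta$ is orthogonal to the roots of $S$. ∎

## 5 Tensor products and branching

### 5.1 The Main Theorem

Fix $J_1,\dots,J_m,S\subset I$, and let $(j_1,\dots,j_\ell)$ be the colors of $x^L$ in Proposition 4.3. Put $v_0=1$. Let $v_r=v_{r-1}s_{j_r}$ if $j_r\in S$ and this increases the length. Otherwise put $v_r=v_{r-1}$, and call $r$ *skipped*. Define
$$v=v_\ell,\qquad\beta_r=v^{-1}v_r\alpha_{j_r},\qquad\mathfrak a=\nu_0+\operatorname{span}_{\mathbb R}\{\beta_r: r\text{ skipped}\}.$$

By *generators* we mean $E_i,F_i$ for $i\in S$, and $K_\beta^{\pm1}$ for $\beta$ in a basis of $\mathfrak h$. Through functional calculus, they define a representation of the free product $\mathfrak A$ of copies of $C[0,\infty]$, one for each generator. Irreducibility and weak containment refer to this $C^*$-algebra.

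**Theorem 5.1.** *We have $v=w_Sw_J$ for some $J\subset S$. Let $\pi$ be the restriction of $\mathcal P^{J_1}_{\lambda_1}\otimes\cdots\otimes\mathcal P^{J_m}_{\lambda_m}$ to the Levi subalgebra of $S$. Then $\pi$ is weakly equivalent to the family $\{\mathcal P_\nu^{J,S}\}_{\nu\in\mathfrak a}$, and is a direct integral of irreducible subrepresentations of members of this family.*

For $S=I$, we have $J=J_1\star\cdots\star J_m$.

### 5.2 Comparison of generators

Put $\pi$ in normal form. Let $y^L,y^R$ be the reductions of the subwords of $x^L,x^R$ with colors in $S$. They are words for $v$ and $v^{-1}$. The following lemma is proved in Section 5.5.

**Lemma 5.2** (Comparison Lemma). *For each $i\in S$, one of the following holds.*

*(a) $K_i$ passes through $y^L$ and through all blocks of $x^L$, with the same transport, and $E_i^L=\mathsf e(K_i,y^L)$.*

*(b) $y^L$ absorbs $K_i$, and $E_i^L\ge\mathsf e(K_i,y^L)$. Moreover, if $K_i$ passes through all blocks of $x^L$ and leaves with color $j\in S$, then $vs_j<v$.*

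In particular, each $v^{-1}\alpha_i$ is simple or negative. Let $S'$ be the set of $i$ in case (a). Then $v^{-1}w_{S'}$ sends all simple roots of $S$ to negative roots. Hence $v=w_Sw_J$, where $J$ is the set of outgoing colors in case (a).

Define a second representation $\pi^0$ on the space of $\pi$. It has the same $F$ and $K$, and
$$E_i^0=E_i^{0R}+E_i^{0L},\qquad E_i^{0L}=\mathsf e(K_i,y^L),\qquad E_i^{0R}=\mathsf e(y^R,K_i^{-1}).$$
Let $Z^0_\gamma$ be the elements (3.5) formed from $y^L,y^R$.

**Lemma 5.3.** *The representation $\pi^0$ is a multiple of $\int_{\mathfrak a}^\oplus\mathcal P^{J,S}_\nu\,d\nu$.*

*Proof.* After one unitary conjugation, the $\log Z^0_\gamma$ are commuting affine functions of positions and momenta. Their joint spectrum is therefore an affine space with Lebesgue measure. It suffices to find which $Z^0_\gamma$ are scalars.

Reduce $x^L$ from the left, one letter at a time, and follow the transport of $K_{v\gamma}$. After $r$ steps its weight is $\gamma_r=v_r^{-1}v\gamma$, and $(\gamma_r,\alpha_{j_r})=(\gamma,\beta_r)$. A skipped letter with $(\gamma,\beta_r)=0$ does not affect the transport. So if $\gamma$ is orthogonal to $\beta_r$ for all skipped $r$, then $Z^0_\gamma=Z_\gamma=e^{(\nu_0,\gamma)}$.

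Otherwise, take the last skipped $r$ with $(\gamma,\beta_r)\neq0$. Put $p=x_r$ if $j_r\notin S$, and $p=x_r/y$ if $x_r$ is contracted with $y$. Counting weights gives $\Omega(Z^0_\gamma,p)=2(\gamma,\beta_r)$ in both cases. So $Z_\gamma^0$ is not a scalar.

The joint spectrum is thus $\mathfrak a$. By case (a), $Z^0_{\alpha_j}=1$ for $j\in J$, as Definition 3.2 requires. The lemma follows from the Stone–von Neumann theorem. ∎

### 5.3 A phase space estimate

Realize all $\mathcal P_\nu=\mathcal P^{J,S}_\nu$ on $L^2(\mathbb R^n)$, $n=l(v)$, so that the logarithm of each monomial $X$ has a linear symbol $X^t(\zeta,\nu)$, $\zeta\in\mathbb R^{2n}$. Let $\hat\psi(\zeta)=\langle\phi_\zeta,\psi\rangle$ be the isometric transform given by Gaussian coherent states. For $1\le\Lambda\le\infty$, put
$$Q_\Lambda=\sum_{X\text{ a generator}}f\Big(\frac{X}{1+e^{-\Lambda}X}\Big).$$
Each summand is operator monotone in $X$, and $Q_\Lambda\in\mathfrak A$ for finite $\Lambda$.

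**Lemma 5.4.** *There is a constant $C$, independent of $\nu$ and $\Lambda$, such that in $\mathcal P_\nu$*
$$\int\min(|\zeta|+|\nu|,\Lambda)^2\,|\hat\psi(\zeta)|^2\,d\zeta\le C\,\langle\psi,(1+Q_\Lambda)\psi\rangle.\tag{5.1}$$

*Proof.* For a non-scalar monomial $X$, the operator $G(X)$ is multiplication by $e^{-\mathrm if(e^u)}$ in suitable coordinates. The derivatives of this phase of order at least two are bounded. Its first derivative differs from a multiple of $\max(u,0)$ by a bounded function. Integration by parts gives, as in [CNR],
$$|\langle\phi_{\zeta'},G(X)\phi_\zeta\rangle|\le C_k\,(1+|\zeta'-\kappa(\zeta)|)^{-k}\qquad\text{for all }k.$$
Here $\kappa$ is the piecewise linear shear that tropicalizes conjugation by $G(X)$. The constants are independent of $\nu$ and of rescalings.

By Schur's test, $G(X)$ transports norms of $\hat\psi$ with Lipschitz weights $\ge1$ along $\kappa$, up to constants depending only on the Lipschitz constant. For a monomial, the distribution of $X^t$ under $|\hat\psi|^2$ is the spectral distribution of $\log X$ convolved with a Gaussian.

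It follows that every conjugate $X$ of a monomial by a product of such dilogarithms has a homogeneous piecewise linear symbol $X^t$, and
$$\|\min(X^t_+,\Lambda)\hat\psi\|\le C\big(\|\psi\|+\|\min(\log_+X,\Lambda)\psi\|\big).\tag{5.2}$$
Letting $y\to\infty$ in (3.1) extends this to all strand operators. On symbols, Coxeter moves become Lusztig's transition maps, and the sum in (3.1) becomes a maximum.

We apply (5.2) to the following finite list of operators, each bounded above by a generator:

- the $K_\beta^{\pm1}$;
- the letters of both halves, in all their reduced forms;
- the $E_i^L$ and $E_i^R$;
- for each passing strand whose outgoing letter $M$ differs from its incoming letter, an operator $M/x$ bounded by that strand operator, where $x$ is a letter.

The last operators exist by the mirror image of inequality (5.5) below, whose proof is independent of this subsection.

Suppose all these symbols are $\le0$ at a point. Then $K^t=0$, and $M^t\le0$ for every passing strand. Complete the left word to a word for $w_S$ by appending letters with symbol $0$. The negatives of the symbols form a non-negative Lusztig datum.

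In an expression beginning with $i$, the first coordinate of this datum is $(E_i^L)^t$ or $\max(M^t,(E_i^L)^t)$. It is therefore zero for every $i$. Every element of the crystal $B(\infty)$ other than the highest has some $\varepsilon_i>0$ [Lu]. Since all our conditions are rational and homogeneous, the datum must vanish.

The same argument applies to the right word, so $(\zeta,\nu)=0$. By homogeneity, $|\zeta|+|\nu|\le C\sum X^t_+$, with the sum over our list. Now (5.1) follows from (5.2) and operator monotonicity. ∎

**Corollary 5.5.** *A representation by self-adjoint operators on a separable Hilbert space that is weakly contained in $\{\mathcal P_\nu\}_{\nu\in\mathfrak a}$ is a direct integral of irreducible subrepresentations of the $\mathcal P_\nu$, $\nu\in\mathfrak a$.*

*Proof.* Decompose it into irreducible representations of $\mathfrak A$. Almost every component $\sigma$ is weakly contained in the family, and its generators have no spectral mass at $\infty$.

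Let $\xi$ be a unit vector of $\sigma$. By dominated convergence, $\langle\xi,Q_\Lambda\xi\rangle=o(\Lambda^2)$. Fix $\Lambda$ with $C\langle\xi,(1+Q_\Lambda)\xi\rangle<\Lambda^2/2$.

By [Di, §3.4], the state of $\xi$ is a limit of vector states of unit vectors $\psi_k\in\mathcal P_{\nu_k}$. By (5.1), eventually $|\nu_k|\le\Lambda$, and half the mass of $\hat\psi_k$ lies in $|\zeta|\le\Lambda$. Along a subsequence, $\nu_k\to\nu\in\mathfrak a$ and $\psi_k$ converges weakly to some $\psi\ne0$.

By strong continuity in $\nu$, we get $\|\mathcal P_\nu(a)\psi\|\le\|\sigma(a)\xi\|$ for all $a\in\mathfrak A$. Thus $\sigma(a)\xi\mapsto\mathcal P_\nu(a)\psi$ is a nonzero bounded intertwiner. ∎

### 5.4 Proof of the Main Theorem

Choose $\gamma$ with $(\gamma,\alpha_j)=0$ for $j\in J$ and $(\gamma,\alpha_j)>0$ for $j\in S\setminus J$. Put
$$P=\frac{\log Z^0_\gamma}{\pi b^2},\qquad\sigma_s=\operatorname{Ad}e^{\mathrm isP},\qquad D(U)=P-U^*PU=\mathrm iU^*\partial_s\sigma_s(U)\big|_{s=0}.$$
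The operator $P$ commutes with $y^L,y^R$ and $K$.

The unitaries to which we apply $D$ are finite products of Gaussians and dilogarithms of monomials, possibly after adjoining a letter on which they do not depend. They preserve the Schwartz space $\mathscr S$, and so does $P$. We compute on $\mathscr S$, where
$$D(UV)=V^*D(U)V+D(V).$$

**Step 1: positivity.** Let $i$ be in case (b). If $K_i$ leaves $x^L$ as a letter $M$ of color $j\in S$, move $y^L$ to end with a letter $y$ of color $j$, and put $\epsilon=M/y$. Otherwise put $\epsilon=0$. Define $V(a)$ by
$$G(aE_i^L)=G(a\epsilon)\,V(a)\,G(aE_i^{0L}).\tag{5.3}$$

By (3.2), $V(a)$ commutes with the system of $y^L$. By rigidity it commutes with the letters of $y^L$. It has weight zero, so it also commutes with $y^R$. Conjugation by powers of $K_\beta$ only rescales $a$.

Now $Z_\gamma^0$ is $K_{v\gamma}^2$ times a monomial in $y^L,y^R$, in which $y$ has exponent $\langle\gamma,\alpha_j^\vee\rangle$. Therefore
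$$\sigma_sV(a)=V(e^{s\delta}a),\qquad\sigma_s\epsilon=e^{s\delta'}\epsilon,$$
where
$$\delta=-2(v\gamma,\alpha_i)>0,\qquad\delta'=\delta+2(\gamma,\alpha_j)\ge\delta.$$

Differentiate (5.3) in $s$, and subtract $\delta$ times its derivative in $\log a$. The contribution of $V$ cancels, and that of $\epsilon$ is non-negative. We obtain
$$D(G(aE_i^L))\ge\delta\,\Phi^L(a),\qquad\Phi^L(a):=\varphi(aE_i^L)-\varphi(aE_i^{0L}).$$
By the Comparison Lemma and the operator monotonicity of $\varphi$, we have $\Phi^L(a)\ge0$.

Combining this with its mirror image, and using $G(aE_i)=G(aE_i^R)G(aE_i^L)$, gives
$$D(G(aE_i))\ge\delta\,\Phi^L(a)+\delta\,G(aE_i)^*\Phi^R(a)G(aE_i)\ge0.\tag{5.4}$$
In case (a), $E_i=E_i^0$ and $D(G(aE_i))=0$.

Letting $s\to-\infty$ in (5.3) also shows that $\sigma_s(E_i)\to E_i^0$. Hence $\pi^0$ is weakly contained in $\pi$.

**Step 2: summability.** Let $H=T^2$. Write (4.3) as $T=U_2\,\Theta(X,E)\,U_1$. The unitaries $U_1,U_2$ depend only on $F$, $K$ and auxiliary operators. They therefore commute with $P$ and with $H$.

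Fix $i$ in case (b). Compute $\Theta(X,E)$ using a reduced word whose last letter $c$ has color $i$. By (5.4), every factor has $D\ge0$. Hence
$$D(H)\ge D(T)\ge U_1^*\,D(G(cE_i))\,U_1\ge0.$$

By Lemmas 5.3 and 5.4, together with $E^0\le E$,
$$\|P\Psi\|^2\le C\langle\Psi,(1+Q_\infty)\Psi\rangle,$$
where $Q_\infty$ is taken in $\pi$. The right side is finite on $\mathscr S$ and invariant under $H$. Thus $\langle H^n\Psi,PH^n\Psi\rangle$ is bounded. Telescoping gives
$$\sum_{n\ge0}\langle H^n\Psi,D(H)H^n\Psi\rangle<\infty.$$

Take $U_1\Psi=\psi\otimes\chi$, where $\psi,\chi$ are Schwartz vectors and the spectral measure of $c$ in $\chi$ is equivalent to Lebesgue measure. Then (5.4) shows that, for almost every $a$,
$$\sum_n\langle H^n\psi,\Phi^L(a)H^n\psi\rangle<\infty,\qquad\sum_n\langle H^n\psi_a,\Phi^R(a)H^n\psi_a\rangle<\infty,$$
where $\psi_a=G(aE_i)\psi$.

**Step 3: convergence.** By (2.1), $\Phi^L(a)$ is an integral, with positive density, of the positive contractions
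$$r^L(s)=(1+sE_i^{0L})^{-1}-(1+sE_i^L)^{-1}.$$
Let $\psi$ run over a countable dense set. We find that $r^L(s)H^n\to0$ strongly for almost every $s$. Since $\psi_a\to\psi$ as $a\to0$, the same holds for $r^R(s)$.

These resolvents span a dense subspace of $C_0[0,\infty)$. Hence
$$\big(h(E_i^L)-h(E_i^{0L})\big)H^n\to0\quad\text{strongly}$$
for $h\in C_0[0,\infty)$, and likewise on the right.

We have $E_i^{0L}\le E_i^L\le E_i$, and $H$ commutes with $E_i$. So the spectral distributions of $E_i^{0L}$ and $E_i^L$ in the vectors $H^n\psi$ are tight, and the same is true on the right. The convergence therefore extends to all bounded continuous $h$. In particular,
$$\langle G(aE_i^{0R})^*H^n\psi',\,G(aE_i^{0L})H^n\psi\rangle\longrightarrow\langle\psi',G(aE_i)\psi\rangle.$$

A weak limit of unitaries that is itself unitary is a strong limit. Thus $H^{-n}E_i^0H^n\to E_i$. The other generators of $\pi^0$ and $\pi$ coincide and commute with $H$. So $\pi$ is weakly contained in $\pi^0$.

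By Step 1 and Lemma 5.3, $\pi$ is weakly equivalent to $\{\mathcal P_\nu\}_{\nu\in\mathfrak a}$. Corollary 5.5 completes the proof. ∎

### 5.5 Proof of the Comparison Lemma

A *piece* for the color $k$ is an alternating word with colors $(l,k,l,\dots)$ and length $m_{kl}-1$. A letter of color $k$ passes through it.

We use the following observation. Suppose $w\alpha_k$ is simple. Write $w=w'u$, with $u\in W_{\{k,l\}}$ and $w'$ minimal in its coset. Then $u\alpha_k$ is simple, because $w'$ sends $\alpha_k$ and $\alpha_l$ to positive roots. So $u$ is trivial or a reversed piece.

Applying this to inverses shows that a word through which a letter passes can be moved to a concatenation of pieces, each for the current color of that letter.

**Two inequalities.** A piece of length one has strand operator $0$. For a longer piece $d=(x_1,x_2,\dots)$, we claim that
$$\mathsf e(t,d)\ge t/x_2.\tag{5.5}$$
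Extend $d$ by one more alternating letter $p$, and let $d'=(x_2,\dots,p)$. Put $\mathsf e_l=\mathsf e(x_1,d')$. By (3.2) and rigidity, after the Coxeter move the first letter of $dp$ is $G(\mathsf e_l)^*x_2G(\mathsf e_l)$. Corollary 3.4 now gives
$$\mathsf e(t,dp)=G(\mathsf e_l)^*\,\mathsf e(t,d')\,G(\mathsf e_l)\ge\mathsf e(t,d')=t/x_2.$$
Letting $p\to\infty$ proves (5.5).

Next, suppose a word with reduction $y$ begins with a reduced word $x'$ that absorbs $t$. Then $y$ absorbs $t$, and
$$\mathsf e(t,x')\ge\mathsf e(t,y).\tag{5.6}$$
Indeed, move $x'$ to begin with a letter $x_1'$ of the color of $t$, and reduce everything after it. The first letter of $y$ is then $x_1'$ or $x_1'+p$ for some letter $p$. By (2.2), $t/(x_1'+p)\le t/x_1'$.

**The induction.** Fix $i\in S$. After moves inside the blocks, $K_i$ travels through pieces $d_1,d_2,\dots$ of $x^L$, and then either leaves $x^L$ or meets a letter of its current color. These moves do not change $y^L$, by rigidity.

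Let $y^{(s)}$ be the reduction of the letters of $d_1\cdots d_s$ with colors in $S$. Call $s$ *good* if $K_i$ passes through $y^{(s)}$ with the same outgoing letter $M$ and the same strand operator as through $d_1\cdots d_s$. The index $0$ is good. If the end of $x^L$ is reached at a good index, we are in case (a).

Suppose $s$ is good and $M$ has color $k$. If the next letter $p$ has color $k$, then $E_i^L=\mathsf e(K_i,y^{(s)}p)$, and (5.6) gives the inequality in (b). Otherwise, the next piece $(x_1,x_2,\dots)$ begins with some color $l$. There are four cases.

1. *The node $l$ is not adjacent to $k$.* The letter $x_1$ is dropped, appended or contracted. None of these changes $M$ or the strand operator, so $s+1$ is good.

2. *The node $l\in S$ is adjacent to $k$, and $y^{(s)}$ is minimal in its $W_{\{k,l\}}$-coset.* Then $y^{(s)}d_{s+1}$ is reduced, and $s+1$ is good by (3.3).

3. *The node $l\notin S$ is adjacent to $k$.* By (5.5),
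$$E_i^L\ge M/x_2+\mathsf e(K_i,y^{(s)})=\mathsf e(K_i,y^{(s)}x_2).\tag{5.7}$$
The letter $x_1$ is dropped, so (5.6) gives the inequality in (b).

4. *The node $l\in S$ is adjacent to $k$, and $y^{(s)}=y'u$ ends in the reversed piece $u$.* Inequality (5.7) still holds. Let $y$ be the last letter of $u$, and put $\eta=x_1/y=\mathsf e(u,x_1)$. By (3.3) and (3.4), the right side of (5.7) is
$$\mathsf E=M/x_2+\mathsf e(u,M)+\mathsf e(K_i,y').$$
The map $Y\mapsto G(\eta)^*YG(\eta)$ increases the first term by (2.3), since $\Omega(\eta,M/x_2)=-2(\alpha_k,\alpha_l)$. It increases the second term by Corollary 3.4, and fixes the third. Hence $\mathsf E\ge G(\eta)\mathsf EG(\eta)^*$. The latter operator is $\mathsf E$ with $y$ replaced by $y+x_1$. It is thus the strand operator of the reduction of $y^{(s)}x_1x_2$, and (5.6) gives the inequality in (b).

It remains to prove the last assertion of (b). Suppose $K_i$ leaves $x^L$ with color $j\in S$, and let $w$ be the Demazure product of the colors of $x^L$. Then $s_i*w=w*s_j$. Apply the monoid homomorphism that sends $s_l$ to $1$ for $l\notin S$. This gives $s_i*v=v*s_j$. Since $s_i*v=v$, we conclude that $vs_j<v$. ∎

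### 5.6 Remarks on the tensor category and the modular double

Let $\mathcal C(\mathfrak g)$ be the category of direct integrals of irreducible subrepresentations of the $\mathcal P^J_\lambda$. We include the trivial representation, for which $J=I$.

**Corollary 5.6.** *The category $\mathcal C(\mathfrak g)$ is closed under subrepresentations, direct integrals and tensor products. The operator (4.1) gives it a unitary braiding. Restriction to a standard Levi subalgebra maps it into the corresponding category of that subalgebra.*

*Proof.* Apply the proof of Corollary 5.5 to the full parameter spaces of the finitely many $J$. It shows that $\mathcal C(\mathfrak g)$ consists of the representations weakly contained in the family of all $\mathcal P_\lambda^J$. This class is closed under subrepresentations and direct integrals. Theorem 5.1 then gives closure under tensor products and restriction.

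The operator (4.1) is natural in both factors, so it passes to subrepresentations and direct integrals. The hexagon identities follow from $\Theta(X+X',Y)=\Theta(X,Y)\Theta(X',Y)$ for $X$ preceding $X'$, and the same identity in the second argument. ∎

The dual generators of the modular double are powers of $E_i,F_i,K_i$. All the results above therefore hold for the modular double as well.

## 6 Examples

### 6.1 Type $A_n$

Take minimal positive representations, with $J_s=\{2,\dots,n\}$ and $\lambda_s=a_s\varepsilon_1$. Each block has colors $(n,\dots,1)$.

For $m\le n$ factors and $S=I$, the skipped letters in block $s$ have colors $s-1,\dots,1$. Hence
$$J=\{m+1,\dots,n\},\qquad\mathfrak a=\Big\{\sum_{k=1}^m\nu_k\varepsilon_k:\ \sum_k\nu_k=\sum_sa_s\Big\}.$$
This is the continuous form of the rule that a product of $m$ symmetric powers contains only diagrams with at most $m$ rows.

For $m=1$ and $S=\{1,\dots,n-1\}$, only the first letter is skipped. The restriction is then built from minimal representations of the Levi subalgebra, with $\mathfrak a=a_1\varepsilon_1+\mathbb R(\varepsilon_1-\varepsilon_{n+1})$.

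### 6.2 Type $E$

In Bourbaki labelling, the tables of [He] give the following types of components.

| $\mathfrak g$ | $I\setminus J_1$ | $I\setminus J_2$ | $J_1\star J_2$ |
|---|---|---|---|
| $E_6$ | $\{1\}$ | $\{1\}$ | $\{2,4,5\}$ |
| $E_6$ | $\{1\}$ | $\{6\}$ | $\{3,4,5\}$ |
| $E_7$ | $\{7\}$ | $\{7\}$ | $\{2,3,4,5\}$ |
| $E_8$ | $\{8\}$ | $\{8\}$ | $\{2,3,4,5\}$ |

For every other pair of proper subsets in type $E_8$, we have $J_1\star J_2=\emptyset$. Those tensor products involve only constituents of the maximal positive representations.

## 7 Further discussions

The proof shows that the generators of $\pi^0$ converge to those of $\pi$ under conjugation by powers of $T^2$. Convergence of the whole Weyl family is not proved here. We expect the following refinement, in which $c$ is the number of skipped letters minus $\dim\mathfrak a$.

**Conjecture 7.1.** *There is a polyhedral chamber $\mathfrak a^+\subset\mathfrak a$ such that*
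$$\pi\simeq\int^\oplus_{\mathfrak a^+}\mathcal P^{J,S}_\nu\otimes L^2(\mathbb R^c)\,d\nu.$$

For products of two maximal positive representations in type $A$, this is the theorem of [SS1, SS2]. In general it should follow from the existence and completeness of wave operators for the ribbon operators of $\pi$ and $\pi^0$. The main missing step is to exclude spectrum on the walls of $\mathfrak a^+$.

## References

[Be] A. Berenstein, *Group-like elements in quantum groups and Feigin's conjecture*, arXiv:q-alg/9605016.

[BK] A. Berenstein, D. Kazhdan, *Geometric and unipotent crystals II: From unipotent bicrystals to crystal bases*, arXiv:math/0601391.

[BT] A. Bytsko, J. Teschner, *R-operator, co-product and Haar-measure for the modular double of $U_q(\mathfrak{sl}(2,\mathbb R))$*, Comm. Math. Phys. 240 (2003).

[CNR] E. Cordero, F. Nicola, L. Rodino, *Time-frequency analysis of Fourier integral operators*, Commun. Pure Appl. Anal. 9 (2010).

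[Di] J. Dixmier, *$C^*$-algebras*, North-Holland, 1977.

[DJM] K. De Commer, G. Janssens, W. Malfait, *Haar measure for totally positive split real semisimple quantum groups of classical type*, arXiv:2610.13213.

[DSSV] K. De Commer, G. Schrader, A. Shapiro, C. Voigt, *Quantum $SL^+(N,\mathbb R)$ as a locally compact quantum group*, arXiv:2512.21579.

[FG1] V. Fock, A. Goncharov, *Cluster $\mathcal X$-varieties, amalgamation, and Poisson–Lie groups*, Progr. Math. 253 (2006).

[FG2] V. Fock, A. Goncharov, *The quantum dilogarithm and representations of quantum cluster varieties*, Invent. Math. 175 (2009).

[FI] I. Frenkel, I. Ip, *Positive representations of split real quantum groups and future perspectives*, arXiv:1111.1033.

[GS] A. Goncharov, L. Shen, *Quantum geometry of moduli spaces of local systems and representation theory*, arXiv:1904.10491.

[He] X. He, *A subalgebra of 0-Hecke algebra*, arXiv:0904.1786.

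[Ip1] I. Ip, *Positive representations of split real simply-laced quantum groups*, arXiv:1203.2018.

[Ip2] I. Ip, *Positive representations of non-simply-laced split real quantum groups*, arXiv:1205.2940.

[Ip3] I. Ip, *Cluster realization of $\mathcal U_q(\mathfrak g)$ and factorizations of the universal R-matrix*, Selecta Math. 24 (2018).

[Ip4] I. Ip, *Parabolic positive representations of $\mathcal U_q(\mathfrak g_{\mathbb R})$*, arXiv:2008.08589.

[IT] I. Ip, H. Tan, *On the strong irreducibility of positive representations*, arXiv:2612.16352.

[Ka] R. Kashaev, *On the spectrum of Dehn twists in quantum Teichmüller theory*, arXiv:math/0008148.

[Kt] T. Kato, *Smooth operators and commutators*, Studia Math. 31 (1968).

[Lu] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.

[PT] B. Ponsot, J. Teschner, *Clebsch–Gordan and Racah–Wigner coefficients for a continuous series of representations of $U_q(\mathfrak{sl}(2,\mathbb R))$*, Comm. Math. Phys. 224 (2001).

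[Sa] Y. Saito, *PBW basis of quantized universal enveloping algebras*, Publ. RIMS 30 (1994).

[SS1] G. Schrader, A. Shapiro, *Continuous tensor categories from quantum groups I: algebraic aspects*, arXiv:1708.08107.

[SS2] G. Schrader, A. Shapiro, *On $b$-Whittaker functions*, arXiv:1806.00747.

[SV] Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).

[Wo] S. L. Woronowicz, *Quantum exponential function*, Rev. Math. Phys. 12 (2000).
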